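\documentclass[a4paper,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\R}{\mathbb{R}}\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}\newcommand{\Ss}{\mathbb{S}^2}
\newcommand{\Pb}{\mathbb{P}}\newcommand{\eps}{\varepsilon}
\newcommand{\mc}{\mathcal}
\DeclareMathOperator{\Diff}{Diff}\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\diam}{diam}\DeclareMathOperator{\osc}{osc}

\newtheorem*{thmA}{Theorem A}\newtheorem*{thmB}{Theorem B}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}\newtheorem{definition}[theorem]{Definition}

\title[Burnside problem]{The Burnside problem for diffeomorphisms of the two-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

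\begin{document}

\begin{abstract}
We prove that a finitely generated group of $C^\infty$ diffeomorphisms of the two-sphere is finite if each of its elements has finite order. No bound on the orders and no invariant measure is assumed.
\end{abstract}

\maketitle

\section{Introduction}

Much of the work on groups acting on compact manifolds is guided by the following expectation:
\begin{quote}
\emph{Finitely generated groups of diffeomorphisms should obey many of the restrictions that hold for linear groups.}
\end{quote}

One of the oldest such restrictions concerns \emph{periodic} groups, those in which every element has finite order. Schur \cite{Sch} proved that a finitely generated periodic subgroup of $\mathrm{GL}_d(\C)$ is finite. For abstract groups this is false. Ghys and Farb conjectured that it is true in the diffeomorphism group of any compact manifold (see \cite{Fis}).

On the circle the conjecture follows from H\"older's theorem. Guelman and Liousse \cite{GL} proved it, even for homeomorphisms, on orientable surfaces of genus at least two (see also \cite{Seo}). On the sphere the fundamental group gives no help, and the results in the literature need additional hypotheses. Groups with a finite orbit, and groups of even bounded exponent, are treated in \cite{GL}. Conejeros \cite{Con} treats $2$-groups of homeomorphisms of bounded exponent. The closest result to ours is due to Hurtado, Kocsard and Rodr\'{\i}guez-Hertz \cite{HKR}: a finitely generated subgroup of $\Diff^\infty(\Ss)$ is finite if it has \emph{bounded exponent} and \emph{preserves an area form}.

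Both \cite{HKR} and the present paper start from the idea behind the Liv\v{s}ic theorem of Kocsard and Potrie \cite{KP}. For a diffeomorphism cocycle over a hyperbolic system, a closing lemma turns information on periodic data into vanishing of fibered Lyapunov exponents. This vanishing then does the work of a hypothesis of closeness to the identity. A group action defines such a cocycle over a full shift, and its periodic data are the elements of the group.

When the periodic data are trivial, all exponents vanish \cite{AKL}. When they only have finite order, the closing lemmas show that \emph{one} of the two exponents vanishes. In \cite{HKR} the invariant area takes care of the other. Here we show how to exploit a single zero exponent. (In general, exponents of diffeomorphism cocycles need not be visible in the periodic data \cite{Hur}.)

\subsection{Main results}

\begin{thmA}
Every finitely generated periodic subgroup of $\Diff^\infty(\Ss)$ is finite.
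\end{thmA}

Averaging a metric and applying the uniformization theorem, or lifting to the double cover, one obtains the following

\begin{corollary}
Every finitely generated periodic subgroup of $\Diff^\infty(\Ss)$ is smoothly conjugate to a finite subgroup of $\mathrm{O}(3)$. Every finitely generated periodic subgroup of $\Diff^\infty(\R P^2)$ is finite.
\end{corollary}

The main step is the following dynamical statement, in which $\Diff^\infty_+$ denotes the orientation preserving diffeomorphisms.

\begin{thmB}
Every finitely generated periodic subgroup of $\Diff^\infty_+(\Ss)$ preserves a Borel probability measure.
\end{thmB}

In \S\ref{sec:measure} we use an invariant measure to build a faithful projective representation, and so deduce Theorem A from Theorem B.

Theorem B is proved by contradiction. If there is no invariant measure, random products of the generators contract one direction and are neutral in the other, so they have stable curves. In \S\ref{sec:zero} we show that if these curves cross their own translates, then a long random word has infinite order. In \S\ref{sec:cross} we show that they do cross. Otherwise they could be collapsed by conjugacies that keep the generators uniformly quasiconformal, and an invariant measure would appear in the limit.

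\subsection*{Borrowed ideas}
The twisted homology in \S\ref{sec:measure} is that of Deligne and Mostow \cite{DM}. Related signatures were applied to area preserving maps by Gambaudo and Ghys \cite{GG}. The reparametrization in \S\ref{sec:zero} is an elementary case of Yomdin's method \cite{Yom}, close to the geometric times of Burguet \cite{Bur}. Stable curves of definite size at Pliss times are used as in Crovisier and Pujals \cite{CP}. The alternative between crossing and non-crossing stable curves is modelled on the one between random and non-random stable directions in Brown and Rodr\'{\i}guez-Hertz \cite{BR}. Limits of quasiconformal conjugates appear in \cite{HKR}, and Lemma~\ref{lem:lip} uses Minty's parametrization of monotone graphs \cite{Min}.

\section{Preliminaries and notations}

Throughout, $G<\Diff^\infty_+(\Ss)$ is a periodic group and $S$ is a finite symmetric generating set containing the identity. Word length is denoted by $|g|$. An \emph{arc} is an embedded compact interval with more than one point.

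\subsection{Periodic and quasiconformal homeomorphisms}\label{sec:qc}

A periodic map never sends a set onto a proper subset of itself. A periodic orientation preserving homeomorphism of $\Ss$ is conjugate to a rotation \cite{CK}, so it has exactly two fixed points unless it is the identity. By Newman's theorem \cite{New}, homeomorphisms of a fixed order $k>1$ cannot converge uniformly to the identity.

Quasiconformal maps are assumed to preserve orientation. A sequence of $K$-quasiconformal homeomorphisms of $\Ss$ has a subsequence that either converges uniformly to a $K$-quasiconformal homeomorphism, or converges to a constant $p'$ locally uniformly off a point $p$ \cite{GM}. If the maps are periodic, then $p=p'$ in the second case, since otherwise a disc would be sent into its interior. We then say that the subsequence \emph{degenerates at $p$}.

\subsection{The skew-product and its Lyapunov exponents}\label{sec:skew}

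Let $\Omega=S^\Z$, with the shift $\sigma$ and the uniform Bernoulli measure $\Pb$. On $\Omega\times\Ss$ we define
\[
F(\omega,x)=(\sigma\omega,\omega_0(x)),\qquad F^k(\omega,x)=(\sigma^k\omega,g^k_\omega(x)).
\]
We write $g^k$ when $\omega$ is understood. The \emph{time reversal} $(\omega_k)\mapsto(\omega_{-k-1}^{-1})$ preserves $\Pb$ and conjugates $F$ to $F^{-1}$.

As in \cite[\S3]{HKR}, we realize $\sigma$ as a locally maximal horseshoe and extend $F$ to a $C^\infty$ skew-product of $\Ss\times\Ss$ whose fiber maps are locally constant near the horseshoe. Thus Pesin theory \cite{BP} applies to $F$. The fibered exponents of an ergodic $F$-invariant measure are denoted by $\lambda^-\le\lambda^+$.

\begin{lemma}\label{lem:closing}
Every ergodic $F$-invariant measure satisfies $\lambda^-=0$ or $\lambda^+=0$.
\end{lemma}

\begin{proof}
If $\lambda^+<0$, then \cite[Theorem 4.1]{KP} gives a periodic point of $F$ whose fiber derivative has all its eigenvalues inside the unit circle. The case $\lambda^->0$ is symmetric. If $\lambda^-<0<\lambda^+$, Katok's closing lemma \cite{Kat} gives a hyperbolic periodic orbit close to $\Omega\times\Ss$, hence contained in it. In each case some element of $G$ has infinite order.
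\end{proof}

We use the following case of the invariance principle \cite[Theorem B]{AV}. Let $\mu$ be ergodic and project to $\Pb$, with conditional measures $\mu_\omega$ on $\Ss$. If $\lambda^-\ge0$, then $\mu_\omega$ depends only on the future $(\omega_k)_{k\ge0}$. If $\lambda^+\le0$, it depends only on the past $(\omega_k)_{k<0}$.

We call $\mu$ \emph{contracting} if it is ergodic, projects to $\Pb$ and has $\lambda^-<0=\lambda^+$. A probability $\nu$ on $\Ss$ is \emph{stationary} if $\nu=|S|^{-1}\sum_{s\in S}s_*\nu$.

\begin{lemma}\label{lem:types}
Suppose that $G$ preserves no probability measure.
\begin{enumerate}[(a)]
\item Every ergodic measure over $\Pb$ is contracting or is the time reversal of a contracting measure.
\item Under a contracting measure, $x$ is independent of the future. Its law $\nu$ is stationary, $G$-ergodic and non-atomic.
\item Every ergodic stationary measure arises in this way.
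\end{enumerate}
\end{lemma}

\begin{proof}
If $\mu_\omega$ depends only on the past and also only on the future, it is constant, hence $G$-invariant. With Lemma~\ref{lem:closing} this gives (a). Under a contracting measure $\mu_\omega$ depends only on the past, which gives independence and stationarity. Ergodicity of $\nu$ follows from that of $\mu$, and atoms of maximal mass would form a finite invariant set. For (c), the natural extension of $\Pb|_{k\geq0}\times\nu$ is ergodic and its conditional measures depend only on the past. Hence $\lambda^-<0$.
\end{proof}

Stationarity also shows that each density $dg_*\nu/d\nu$ is bounded above and below.

For $z=(\omega,x)$, let $W^s(z)$ be the set of $y\in\Ss$ such that $d(g^kx,g^ky)\to0$ exponentially. For almost every $z$, it equals $\{x\}$ if $\lambda^-=0$, and it is an injectively immersed smooth line if $\lambda^-<0=\lambda^+$. In the second case, a non-constant path through $x$ whose images under $g^k$ have exponentially decaying diameters traces out an arc of this line.

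\subsection{Crossing arcs}

A path \emph{$\eps$-follows} an arc $\alpha$ if it stays within distance $\eps$ of $\alpha$ and joins the $\eps$-neighborhoods of the two endpoints of $\alpha$.

\begin{definition}
Two arcs \emph{cross} if, for some $\eps>0$, every path that $\eps$-follows the first meets every path that $\eps$-follows the second. An arc $\alpha$ is \emph{tangled} if it crosses $h(\alpha)$ for some $h\in G$.
\end{definition}

Crossing is invariant under homeomorphisms and stable under $C^0$-small perturbations. A path closely following an arc has a subpath closely following any given subarc. So two arcs cross as soon as two of their subarcs do. If an arc is a graph across a rectangle, it crosses every arc in the interior of the rectangle that has points strictly on both sides of it.

\begin{lemma}\label{lem:square}
Let $\alpha,\alpha'$ be tangled arcs. If $\eps$ is small, there is no pair formed by an embedded square $Q\subset\Ss$ and an element $g\in G$ such that:
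\begin{enumerate}[(i)]
\item every path in $Q$ from bottom to top has a proper subpath that $\eps$-follows $\alpha$;
\item every path in $Q$ from left to right has a subpath whose image under $g$ $\eps$-follows $\alpha'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\alpha$ cross $h(\alpha)$, let $\alpha'$ cross $h'(\alpha')$, and put $f=g^{-1}h'gh$. Recall that a compact subset of $Q$ that meets every path joining two opposite sides has a component joining the other two sides.

Let $\tau\subset Q$ be an arc from bottom to top, and let $\tau'$ be a proper subarc given by (i). Then $h(\tau')$ meets every path from bottom to top, so it contains an arc $\tau''\subset Q$ from left to right. By (ii), $g^{-1}h'g(\tau'')$ meets every path from left to right, so it contains an arc in $Q$ from bottom to top. This arc is a proper subarc of $f(\tau)$.

Start with a vertical side $\tau$ of $Q$ and repeat this as many times as the order of $f$. We obtain a proper subarc of $\tau$ from bottom to top, which is absurd.
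\end{proof}

\section{Invariant measures and projective representations}\label{sec:measure}

The result of this section is stated for quasiconformal maps because it will also be applied to the limit actions of \S\ref{sec:cross}.

\begin{proposition}\label{pro:measure}
Let $H$ be a finitely generated periodic group of quasiconformal homeomorphisms of $\Ss$. If $H$ preserves a probability measure whose support has at least three points, then $H$ is finite.
\end{proposition}

\begin{proof}[Proof of Theorem A from Theorem B and Proposition~\ref{pro:measure}]
Passing to a subgroup of index at most two, we may assume that the group preserves orientation. By Theorem B it preserves a probability. If Proposition~\ref{pro:measure} does not apply, a subgroup of index at most two fixes a point. The derivative at that point is a faithful linear representation of this subgroup, because periodic diffeomorphisms are isometries of Riemannian metrics. Schur's theorem finishes the proof.
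\end{proof}

A \emph{Pontryagin space of index $q$} is a complex Hilbert space with a Hermitian form $[v,w]=\langle(2\Pi-1)v,w\rangle$, where $\Pi$ is an orthogonal projection of finite rank $q$; see \cite{Bog}. The words \emph{isometry}, \emph{adjoint} and \emph{orthogonal} will refer to $[\cdot,\cdot]$. The \emph{index} of a subspace is the maximal dimension of a positive definite subspace of it. Isotropic subspaces have dimension at most $q$, and invertible isometries satisfy $\|U^{-1}\|=\|U\|$.

\begin{lemma}\label{lem:pont}
Let $\mc G$ be a group of isometries of a Pontryagin space $V$ of index $q$, each of which has a nontrivial power that is scalar. Then there is a representation $\varrho\colon\mc G\to\mathrm{GL}_q(\C)$, sending scalars to scalars, such that the multiplicity of $\lambda$ as an eigenvalue of $\varrho(U)$ is the index of $\ker(U-\lambda)$.
\end{lemma}

\begin{proof}
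Each $U\in\mc G$ splits $V$ into finitely many orthogonal eigenspaces, with eigenvalues of modulus one. We argue by induction on $q$, the case $q=0$ being trivial. There are two situations where the induction hypothesis applies at once. If $R\ne0$ is an invariant isotropic subspace, we add the action on $R$ to the representation associated with $R^\perp/R$. If $V$ is the orthogonal sum of two invariant subspaces of positive index, we add their representations.

Suppose first that $\mc G$ is bounded (this case is known, see \cite{OST}). By the Ryll-Nardzewski theorem, the closed convex hull of the operators $U\Pi U^{-1}$ in the Hilbert--Schmidt norm contains an operator $A$ commuting with $\mc G$. Then $[(2A-1)v,w]$ is an equivalent invariant Hilbert product. We let $\varrho$ be the action on the positive spectral subspace of $[\cdot,\cdot]$ with respect to this product.

Suppose now that $\mc G$ is unbounded. Replace $V$ by an ultrapower, which does not change the indices of eigenspaces. Let $\mc I$ be the set of ultraproducts of bounded sequences $c_nU_n$, with $U_n\in\mc G$ and $c_n\to0$. It contains a nonzero operator, and it is closed under products, adjoints and multiplication by $\mc G$. Every $T\in\mc I$ has isotropic range, hence finite rank.

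Every $T\in\mc I$ is nilpotent. Indeed, let $\lambda\ne0$, and take a small circle around $\lambda$ that avoids the spectrum of $T$. Along the ultrafilter, the resolvents of $c_nU_n$ are uniformly bounded on this circle, and they are holomorphic inside it. So they are bounded at $\lambda$, and $T-\lambda$ is invertible.

Choose a nonzero $T\in\mc I$ of minimal rank. If $TUT\neq0$ for some $U\in\mc G$, then $TU$ maps the range of $T$ onto itself, contradicting nilpotency. Hence the closed invariant subspace $E$ generated by the range of $T$ lies in $\ker T$. Therefore $E^\perp$ contains the range of the adjoint of $T$. If $E\cap E^\perp\neq0$, we are in the first situation above. Otherwise $V=E\oplus E^\perp$, and both summands contain nonzero isotropic vectors, so we are in the second.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:measure}]
Let $m$ be the measure. If it has at least three atoms, a subgroup of finite index fixes three points and is trivial. Otherwise we replace $m$ by its normalized non-atomic part.

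\emph{Graphs.} For $h\in H$ and almost every pair of round circles $C,C'$, the set $C\cap h^{-1}C'$ is finite. To see this, cover $\Ss$ with bounded overlap by discs $D$ of radius $r$. By quasiconformality, $\sum(\diam hD)^2$ is bounded independently of $r$. So the expected number of discs with $D\cap C\ne\emptyset$ and $hD\cap C'\ne\emptyset$ is $O(\sum r\diam hD)=O(1)$, and Fatou's lemma applies. For $h\ne id$ and $C=C'$, the same estimate holds on compact sets without fixed points of $h$, and almost every circle avoids the two fixed points. Also, almost every circle is $m$-null.

We can therefore choose a connected finite union of circles $\Gamma_0$, with faces of mass less than $1/3$, such that each finite union $\Gamma$ of $H$-translates of $\Gamma_0$ is a finite $m$-null graph. These graphs are connected: if two translates were disjoint, one would have a face of mass greater than $2/3$.

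\emph{The Hermitian space.} To a loop $\gamma$ in one of these graphs we assign the holonomy
\[
\exp\Big(6\pi i\int\operatorname{wind}(\gamma,y)\,dm(y)\Big).
\]
The winding number is defined up to an additive integer, which does not affect this value. We obtain a flat Hermitian line bundle $\mc L$ on the direct limit of the graphs. Since $H$ preserves the holonomy, a central extension $\tilde H$ of $H$ by $\mathrm U(1)$ acts on $\mc L$ and on $V_0=\varinjlim H_1(\Gamma;\mc L)$. The twisted intersection forms, computed in regular neighborhoods of the graphs, are compatible with inclusions. They define an invariant Hermitian form on $V_0$.

Given $\Gamma$, identify $\Ss$ with $\hat\C$ by an orientation preserving homeomorphism. Choose a point $p$ in each face of positive mass, and let $w_p\in(0,1)$ be three times that mass. Then $\sum w_p=3$. Modulo its radical, $H_1(\Gamma;\mc L)$ is identified by Poincar\'e duality with the first cohomology of the sphere punctured at these points, with monodromies $e^{2\pi iw_p}$. By \cite[(2.18)--(2.21)]{DM}, for the appropriate sign of the form, this cohomology is the orthogonal sum of a negative definite space and the positive definite plane of forms
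\begin{equation}\label{eq:forms}
(a+bz)\prod_{p\ne\infty}(z-p)^{-w_p}\,dz,\qquad a,b\in\C.
\end{equation}
Thus every $H_1(\Gamma;\mc L)$ has index $2$. The quotient of $V_0$ by its radical completes to a Pontryagin space of index $2$, on which $\tilde H$ acts by isometries. Lemma~\ref{lem:pont} gives a homomorphism $H\to\mathrm{PGL}_2(\C)$.

\emph{Faithfulness.} Let $h\ne id$. Take an $h$-invariant graph $\Gamma$ and an identification in which $h(z)=e^{i\theta}z$. A face preserved by a nontrivial power of $h$ contains $0$ or $\infty$, so the punctures can be chosen invariant. A lift of $h$ then acts on the plane \eqref{eq:forms} with two eigenvalues whose ratio is $e^{i\theta}\ne1$. By Lemma~\ref{lem:pont}, $h$ has nontrivial image. So $H$ is linear, and it is finite by Schur's theorem.
\end{proof}

\section{One zero exponent and elements of infinite order}\label{sec:zero}

In this section and the next we assume that \emph{$G$ preserves no probability measure}. In particular $G$ is infinite. We prove Theorem B assuming the following result, which is established in \S\ref{sec:cross}.

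\begin{theorem}\label{thm:cross}
Let $\mu$ be a contracting measure. For $\mu$-almost every $z=(\omega,x)$, every arc of $W^s(z)$ that contains $x$ is tangled.
\end{theorem}

We will use it through the following

\begin{lemma}\label{lem:limit}
Consider a sequence of orbit segments $(F^k(\omega,y))_{0\le k<t}$, with $t\to\infty$, whose empirical measures on $\Omega$ converge to $\Pb$. Suppose that for a fixed positive proportion of the times $k$ we are given paths $\gamma_k\colon[-1,1]\to\Ss$ with $\gamma_k(0)=g^ky$, uniformly Lipschitz and with diameters bounded below. Suppose that there are constants $C,\eta>0$ such that
\[
\diam g^{i}_{\sigma^k\omega}(\gamma_k)\le Ce^{-\eta|i|}
\]
for all $0\le i\le i_0$, where $i_0\to\infty$ along the sequence, or else for all $-i_0\le i\le0$. Then, along a subsequence, some of these paths converge uniformly to a path $\gamma$ that traces out an arc, and every subarc containing $\gamma(0)$ is tangled.
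\end{lemma}

\begin{proof}
By time reversal it is enough to treat the first case. At the remaining times let $\gamma_k$ be the constant path $g^ky$. Take a limit of the empirical measures of the pairs $(\sigma^k\omega,\gamma_k)$. Its image under $(\omega,\gamma)\mapsto(\omega,\gamma(0))$ is $F$-invariant, and almost every ergodic component of the image projects to $\Pb$. With positive probability, $\gamma$ is non-constant and its forward images shrink exponentially. By \S\ref{sec:skew}, the corresponding components are contracting and $\gamma$ traces out an arc of $W^s$. Now apply Theorem~\ref{thm:cross} to a typical such pair in the support of the limit measure.
\end{proof}

\subsection{Control of derivatives by the Jacobian}

For an integer $m\geq1$, put
\[
\psi(\omega,x)=\tfrac1m\big(\log\Jac g^m_\omega(x)+\chi m\big)^+,\qquad
\Psi_k=\sum_{l=0}^{k-1}\psi\circ F^l,
\]
where $\chi$ is given by the following

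\begin{lemma}\label{lem:psi}
There are $c\in(0,1]$ and $\chi>0$ such that, for every large $m$:
\begin{enumerate}[(a)]
\item for each $\eta>0$ there is $C$ such that, for all $(\omega,x)$ and $k\geq0$,
\[
\log\|Dg^k(x)\|\le\Psi_k+\eta k+C,\qquad\log\Jac g^k(x)\le\Psi_k-\chi k+C;
\]
\item $\Pb\{\omega:\Psi_k(\omega,x)\ge t\}\le2^{k/m+1}e^{-ct}$ for all $x$, $k$ and $t$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:types}, the mean of $\log\Jac\omega_0(x)$ is negative for every stationary measure. The Krylov--Bogolyubov argument gives $m_0$ such that $\sup_x\int\log\Jac g^{m_0}_\omega(x)\,d\Pb<0$. Hence $\sup_x\int(\Jac g^{m_0}_\omega(x))^c\,d\Pb<1$ for some small $c$. By submultiplicativity, there is $\chi>0$ such that
\[
\sup_x\int(\Jac g^m_\omega(x))^c\,d\Pb\le e^{-c\chi m}
\]
for large $m$. Then $\int e^{cm\psi(\omega,x)}d\Pb\le2$ for every $x$. Split the sum $\Psi_k$ into residue classes modulo $m$. The Markov property and convexity give $\int e^{c\Psi_k}d\Pb\le2^{k/m+1}$, and (b) follows.

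The second inequality in (a) follows from the chain rule. For the first, Lemma~\ref{lem:closing} shows that every ergodic measure $\mu$ satisfies
\[
\lambda^+=\max(\lambda^-+\lambda^+,0)\le\int\psi\,d\mu .
\]
So the continuous subadditive sequence $\log\|Dg^k\|-\Psi_k$ has non-positive growth rate for every ergodic measure. By the semi-uniform subadditive ergodic theorem \cite{Scr}, the same is true of its supremum.
\end{proof}

We now fix constants. Choose $\eps>0$ so small that $\beta:=16\eps/c$ satisfies $\beta<10^{-5}c\chi$, and put
\[
\delta=\eps/4,\qquad\zeta=12\beta,\qquad T=\lceil\beta/\delta\rceil.
\]
Then fix a large $m$ with $(T+1)/m<c\delta$. For an integer $n$, which will tend to infinity, put $N=(T+1)n$ and $\rho=e^{-\eps n}$.

Choose a $\rho^3$-dense set $\mc N\subset\Ss$ with $O(\rho^{-6})$ points. By Lemma~\ref{lem:psi}(b) and the law of large numbers, there are sets $\Omega_n\subset\Omega$, depending only on $\omega_0,\dots,\omega_{N+m-1}$, such that $\Pb(\Omega_n)\to1$ and:
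\begin{itemize}
\item $\Psi_N(\omega,y)\le\beta n/2$ for all $\omega\in\Omega_n$ and $y\in\mc N$;
\item $\frac1t\sum_{k<t}\delta_{\sigma^k\omega}\to\Pb$, uniformly in $\omega\in\Omega_n$ and $t\in[n/3,N]$.
\end{itemize}
The main result of this section is the following

\begin{proposition}\label{pro:prop}
For large $n$, if $\omega\in\Omega_n$ and $x\in\Ss$ satisfy $\Psi_n(\omega,x)\le\delta n$, then $\Psi_N(\omega,x)\le\beta n$.
\end{proposition}

\begin{proof}[Proof of Theorem B]
Fix $x\in\Ss$. Let $\omega$ be the periodic sequence obtained by repeating a uniformly random word of length $(T+2)n$. With probability tending to one, $\sigma^{jn}\omega\in\Omega_n$ for every $j$, and $\Psi_n(\omega,x)\le\delta n$. Fix such an $\omega$, with $n$ large.

Call $j$ \emph{clean} if $\Psi_n(F^{jn}(\omega,x))\le\delta n$. Thus $0$ is clean. Since $\beta\le T\delta$, Proposition~\ref{pro:prop} shows that each clean $j$ is followed by a clean $j'\in(j,j+T]$. By Lemma~\ref{lem:psi}(a), the logarithm of the Jacobian between times $jn$ and $j'n$ is at most $\beta n-\chi n+C<-1$. Hence $\inf_k\Jac g^k_\omega(x)=0$.

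But $\omega$ is periodic and $g^{(T+2)n}_\omega$ has finite order, so there are only finitely many distinct maps $g^k_\omega$. This is a contradiction.
\end{proof}

\subsection{Proof of Proposition~\ref{pro:prop}}

We first need a finite time version of the stable manifold theorem.

\begin{lemma}\label{lem:chart}
For each $C$ there is $C'$ with the following property. Let $(\omega,y)\in\Omega\times\Ss$, let $h\ge1$, and let $v\in T_y\Ss$ be a unit vector. Suppose that, for $0\le l\le i\le h$,
\[
\big|\log|Dg^iv|\big|\le2\zeta i+C,\qquad
\log\frac{\Jac g^i(y)}{\Jac g^l(y)}\le-\chi(i-l)+\zeta i+C.
\]
Then there is an embedding $Q\colon[-1,1]^2\to\Ss$ with $Q(0,0)=y$ such that:
\begin{enumerate}[(i)]
\item its image contains the ball of radius $e^{-22\zeta h}/C'$ about $y$;
\item the verticals $Q(u,\cdot)$ are $C'$-bi-Lipschitz and uniformly $C'e^{-\zeta h}$-close to $Q(0,\cdot)$;
\item for $i\le h$, the image of each vertical under $g^i$ has diameter at most $C'e^{-\chi i/4}$.
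\end{enumerate}
\end{lemma}

\begin{proof}
Use oriented normal coordinates at $g^iy$, with first axis along $Dg^iv$. The map $\omega_i$ has bounded second derivatives, and its linear part is $(X,Y)\mapsto(a_iX+b_iY,d_iY)$, with $a_i,d_i>0$. For small constants $p,q>0$, put
\[
p_i=p\,|Dg^iv|\,e^{-11\zeta i},\qquad
q_i=q\max_{0\le l\le i}\ e^{-9\zeta l}\prod_{j=l}^{i-1}\Big(\frac{d_j}{a_j}\,e^{11\zeta+\chi/2}\Big).
\]
The hypotheses give $\prod_{j=l}^{i-1}d_j/a_j=O(e^{-\chi(i-l)+9\zeta i})$. Since $20\zeta\le\chi/2$, we get $qe^{-9\zeta i}\le q_i=O(q)$. Also $p_i=O(pe^{-9\zeta i})$.

Rescale the rectangle $|X|\le p_i$, $|Y|\le q_ip_i$ to $[-1,1]^2$. The rescaled maps fix the origin. They are within $O(q+p/q)$, in the $C^1$ norm, of diagonal maps with entries $e^{11\zeta}$ and $\lambda_i\in(0,e^{-\chi/2}]$. Choose $q$ and then $p$ so that this error is much smaller than $\zeta$, $\chi$ and $e^{-\chi}$.

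Then the preimage of a $1$-Lipschitz graph $X=w(Y)$ in one square meets the previous square in another such graph. Along these graphs the vertical coordinate contracts by at least $e^{-\chi/4}$. Nearly horizontal curves stay nearly horizontal and expand by at least $e^{\zeta}$. The maximum norm of a point grows by at most $e^{22\zeta}$ at each step. Let $Q(u,\cdot)$ be the $h$-th preimage of the segment $X=u$, parametrized by $Y$. Properties (i)--(iii) follow.
\end{proof}

We also record a consequence of Lemma~\ref{lem:psi}(a), obtained by induction on time since $\psi$ is Lipschitz in $x$:
\begin{itemize}
\item[$(*)$] Fix $0<\theta<\theta'$. If $k\le N$ and $\Psi_k(\omega,x)\le\theta n$, then for large $n$ we have $\Psi_k\le\theta n+1$ on the ball of radius $e^{-\theta'n}$ about $x$. Up to time $k$, the images of this ball have diameter at most $e^{-(\theta'-\theta)n+o(n)}$.
\end{itemize}

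Suppose that Proposition~\ref{pro:prop} fails for a sequence $n\to\infty$, with counterexamples $(\omega,x)$ depending on $n$. We shall construct squares contradicting Lemma~\ref{lem:square}. We pass to subsequences without further mention.

\subsubsection*{Step 1: an expanded curve}
Let $D_k$ be the closed disc about $x$ of radius $\rho(1-k/2N)$. By $(*)$,
\begin{equation}\label{eq:first}
\Psi_n\le\delta n+1\text{ on }D_0,\qquad\diam g^kD_0\le e^{-\eps n/2}\text{ for }k\le n.
\end{equation}
Let $t\le N$ be the first time at which $\|Dg^t(y)\|\ge\rho^{-2}$ for some $y\in D_t$. Such a time exists: otherwise $x$ would stay $O(\rho)$-close to the orbit of a point of $\mc N$, giving $\Psi_N(\omega,x)\le\beta n$. Comparing with points of $\mc N$ in the same way, we get
\begin{equation}\label{eq:second}
\Psi_t\le\beta n\text{ on }D_{t-1}.
\end{equation}
By \eqref{eq:first}, $t>n$. There is a geodesic $\gamma\colon[-1,1]\to D_{t-1}$ of speed $\rho/2N$ such that $\gamma(0)=y$ and
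\begin{equation}\label{eq:exp}
|(g^t\gamma)'(0)|\ge e^{\eps n}/2N.
\end{equation}

\subsubsection*{Step 2: the curve comes to follow a tangled arc}
Extend the generators to smooth maps of $\R^3$, and let $M\geq1$ bound their first derivatives along $\Ss$. Put $\eta=\eps/(2T+2)$ and choose an integer $r\ge2$ with $e^{\eta r}\ge2M$. For a curve $\tau\colon[-1,1]\to\Ss$, let $\|\tau\|=\max_{1\le j\le r}\sup|\tau^{(j)}|$.

By the chain rule, there is $a\in(0,1)$ such that $\|\tau\|\le a$ implies
\[
\sup|(s\tau)^{(j)}|\le M\sup|\tau^{(j)}|+a/2,\qquad 1\le j\le r,\ s\in S.
\]
By interpolation, there is $a'>0$ such that $\|\tau\|\le a$ and $\diam\tau<a'$ imply $\sup|\tau^{(j)}|\le a/2M$ for $1\le j<r$.

Define $\gamma_k(u)=g^k\gamma(c_ku)$ inductively, starting with $c_0=1$. Call $k$ \emph{large} if $\diam\gamma_k\ge a'$. Put $c_{k+1}=c_ke^{-\eta}/2M$ if $k$ is large, and $c_{k+1}=c_ke^{-\eta}$ otherwise. The preceding inequalities give $\|\gamma_k\|\le a$ for all $k$.

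Comparing with \eqref{eq:exp}, we see that the number $L$ of large times $k<t$ satisfies $(2M)^L\ge e^{\eps n/2}/2N$. So a fixed positive proportion of the times are large, and by \eqref{eq:first} they all exceed $n$. Since $c_k\le e^{-\eta i}c_{k-i}$, the $i$-th backward image of $\gamma_k$ has diameter at most $2e^{-\eta i}$, for $i\le k$.

Lemma~\ref{lem:limit} now gives a tangled arc $\alpha'$, times $k\in(n,t)$ and intervals $J\subset[-1,1]$ such that $g^k\gamma|_J$ $o(1)$-follows $\alpha'$.

\subsubsection*{Step 3: good times}
Choose $u\in J$ such that $|(g^k\gamma)'(u)|$ is bounded below independently of $n$. Put
\[
v_l=(g^l\gamma)'(u),\qquad e_l=\log\frac{|v_{l+1}|}{|v_l|},\qquad\psi_l=\psi\big(F^l(\omega,\gamma(u))\big).
\]
By \eqref{eq:second} and Lemma~\ref{lem:psi}(a), $|v_n|\ge e^{-\beta n-o(n)}$. Hence $\sum_{l<n}e_l\ge-\beta n-o(n)$.

Let $b_l=2\psi_l+\beta-e_l$. By \eqref{eq:first} and Lemma~\ref{lem:psi}(a), there is $C$ independent of $n$ such that
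\[
\sum_{l<n}b_l\le3\beta n,\qquad\sum_{l\in I}b_l\ge\sum_{l\in I}\psi_l-C\quad\text{for every interval }I.
\]
Call $j<n$ \emph{good} if $\sum_{l=j}^{j+i-1}b_l\le\zeta i+C$ for all $i\le n-j$. Going from left to right, we cover the other times by disjoint intervals $I$ on which the sum exceeds $\zeta|I|+C$. Each gap between them contributes at least $-C$. So their total length is at most $(3\beta n+C)/\zeta=n/4+O(1)$, and there are at least $n/5$ good times $j<n/2$.

At a good time, the sums over $[j,j+i)$ satisfy
\[
\sum\psi_l\le\zeta i+2C,\qquad\Big|\sum e_l\Big|\le2\zeta i+3C.
\]
Together with the Jacobian estimate in Lemma~\ref{lem:psi}(a), this shows that Lemma~\ref{lem:chart} applies at $F^j(\omega,\gamma(u))$, with $v=v_j/|v_j|$ and
\[
h=\lfloor\eps n/50\zeta\rfloor=\lfloor cn/9600\rfloor.
\]
Let $Q_j$ be the resulting square.

\subsubsection*{Step 4: the square}
Apply Lemma~\ref{lem:limit} to the verticals $Q_j(0,\cdot)$. We get good times $j<n/2$ for which they converge to an arc whose middle half $\alpha$ is tangled.

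Since $22\zeta h\le0.44\,\eps n$, Lemma~\ref{lem:chart}(i) and \eqref{eq:first} show that $Q_j$ contains $g^j\gamma(J)$. Let $Q$ be the union of the verticals of $Q_j$ that meet $g^j\gamma(J)$, and put $g=g^k(g^j)^{-1}$.

After $h$ steps, each of these verticals has diameter $O(e^{-\chi h/4})$, which is less than $e^{-2\beta n}$. By \eqref{eq:second} and $(*)$, its image under $g$ has diameter $o(1)$. In particular, the endpoints of $g^j\gamma(J)$ lie on different verticals, so $Q$ is an embedded square.

The set $g(Q)$ is $o(1)$-close to $\alpha'$, and every path in $Q$ from left to right meets the verticals through those two endpoints. This gives condition (ii) of Lemma~\ref{lem:square}. Condition (i) follows from Lemma~\ref{lem:chart}(ii). This contradiction proves Proposition~\ref{pro:prop}.\qed

\section{Stable curves cross their translates}\label{sec:cross}

This section is devoted to the proof of Theorem~\ref{thm:cross}. We fix a contracting measure $\mu$, and denote by $\nu$ its marginal on $\Ss$.

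\subsection{Entropy along stable manifolds}

Let $\xi$ be a measurable partition subordinate to the stable manifolds of the smooth extension of $F$, with relatively compact atoms. We choose it so that the future of $\omega$ is constant on each atom. Then $x'\in W^s(z)$ whenever $(\omega',x')\in\xi(z)$.

\begin{lemma}\label{lem:LY}
\begin{enumerate}[(a)]
\item The conditional law of $x$ given $\xi$ is almost surely non-atomic.
\item Let $u\in L^2(\nu)$ be such that $(\omega,x)\mapsto u(gx)$ is $\xi$-measurable for every $g\in G$. Then $\int u\circ g\,d\nu=\int u\,d\nu$ for every $g\in G$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $w_n$ be the random word $\omega_{-1}\cdots\omega_{-n}$. We first show that
\begin{equation}\label{eq:LY}
H_\mu(w_n\mid\xi)=n\log|S|-o(n).
\end{equation}
Since $\lambda^+=0$, the fibered Ruelle inequality \cite{BB} gives $h_\mu(F)=\log|S|$. Hence $H_\mu(\mc P_n\mid w_n)=o(n)$ for every partition $\mc P$ of finite entropy, where $\mc P_n=\bigvee_{k<n}F^k\mc P$.

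Let $V(z,n,r)$ be the set of points whose first $n$ backward iterates stay $r$-close to those of $z$ along the stable manifolds of the extension. By Ledrappier and Young \cite[Part II, \S7.2]{LY}, almost everywhere
\[
\lim_{r\to0}\liminf_{n\to\infty}-\tfrac1n\log\mu^\xi_z\big(V(z,n,r)\big)=h_\mu(F).
\]
Take a set $A$ of measure close to one on which local stable manifolds have uniform size, and on which intrinsic and ambient distances are uniformly comparable along them and along the atoms of $\xi$. Let $\tau$ be the backward return time to $A$, and let $M$ be a Lipschitz constant for the inverse of the extension. For any $r'>0$, Ma\~n\'e's lemma \cite[Lemma 2]{Man} gives a partition of finite entropy with $\diam\mc P(z)\le r'M^{-\tau(z)}$ on $A$. If $r'$ is small, induction over the returns gives $\xi(z)\cap\mc P_n(z)\subset V(z,n,r)$ for $z\in A$. By Fatou's lemma, $\liminf\frac1nH_\mu(\mc P_n\mid\xi)$ can therefore be made arbitrarily close to $\log|S|$. This proves \eqref{eq:LY}.

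Now let $\pi$ be a $G$-equivariant measurable map on $(\Ss,\nu)$, and suppose that $\nu'=\pi_*\nu$ is not invariant. Then its Furstenberg entropy
\[
h'=\int\log\frac{d(\omega_{-1})_*\nu'}{d\nu'}(\pi x)\,d\mu
\]
is positive. Let $E_n(y)$ be the set of words $w$ of length $n$ with $(dw_*\nu'/d\nu')(y)\ge e^{nh'/2}$. By stationarity, $|E_n(y)|\le|S|^ne^{-nh'/2}$. By the ergodic theorem, almost surely $w_n\in E_n(\pi x)$ for all large $n$. If $\pi(x)$ agreed with a $\xi$-measurable function on a set of positive measure, this would contradict \eqref{eq:LY}.

Taking $\pi=id$ gives (a). Taking $\pi(x)=(u(gx))_{g\in G}$ gives (b).
\end{proof}

\subsection{A box of stable arcs}

We choose a small compact piece $Z$ of a Pesin block, of positive measure and equal to the support of the normalized restriction $\mu_Z$ of $\mu$. We also choose smooth coordinates $(X,Y)$ near a square $B=[-2,2]^2$, by rescaling the Pesin chart at a point of $Z$. A \emph{vertical graph} is a curve $X=f(Y)$, $|Y|\le2$, in $B$ with $|f'|\le1$. These choices can be made so that the following hold for some $\kappa>0$ and all large $n$.
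\begin{itemize}
\item[(Z1)] For $z=(\omega,x)\in Z$, the point $x$ lies in $[-\frac12,\frac12]^2$ and on a vertical graph $\ell(z)\subset W^s(z)$. The corresponding function $f_z$ satisfies $|f_z|\le\frac12$ and depends continuously on $z$ in the $C^2$ topology.
\item[(Z2)] The arc $g^n\ell(z)$ has length at most $e^{-\kappa n}$. If $F^nz\in Z$, it is contained in $\ell(F^nz)$.
\item[(Z3)] Let $z,F^nz\in Z$ and $e^{-\kappa n}\le d\le e^{-\kappa n/10}$. If a vertical graph passes within distance $d$ of $g^nx$, its preimage under $g^n$ contains a vertical graph that is uniformly $de^{\kappa n/100}$-close to $\ell(z)$.
\end{itemize}
These are standard consequences of the graph transform in Pesin charts of small tolerance \cite{BP}. In (Z3) we use that the exponent transverse to $W^s$ is zero.

\begin{lemma}
If $\ell(z_1)$ crosses $h\,\ell(z_2)$ for some $z_1,z_2\in Z$ and $h\in G$, then the conclusion of Theorem~\ref{thm:cross} holds.
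\end{lemma}

\begin{proof}
The crossing persists when $z_1,z_2$ vary in two subsets of $Z$ of positive measure. The backward orbit of almost every $z=(\omega,x)$ visits both infinitely often. By (Z2), every arc of $W^s(z)$ with $x$ in its interior then contains translates of two such arcs, and so it is tangled.

By Lemma~\ref{lem:LY}(a), almost every $x$ is accumulated from both sides in $W^s(z)$ by points with this property. So arcs with an endpoint at $x$ are tangled too.
\end{proof}

From now on we assume that
\begin{equation}\tag{NC}\label{eq:NC}
\text{no two of the arcs }g\,\ell(z),\ g\in G,\ z\in Z,\text{ cross},
\end{equation}
and look for a contradiction. In particular, the functions $f_z$ are totally ordered by pointwise inequality. Their graphs could still touch, and we need the following

\begin{lemma}\label{lem:atoms}
For every $p\in B$, $\mu_Z\{z:p\in\ell(z)\}=0$.
\end{lemma}

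\begin{proof}
Suppose that this set, which we call $Z_p$, has positive measure. The law of $\ell(z)$ has no atoms: otherwise recurrence and (Z2) would give an element of $G$ sending an arc strictly into itself. So there are $z^\pm\in Z_p$ and a set $Z'\subset Z_p$ of positive measure such that, for $z\in Z'$, we have $f_{z^-}\le f_z\le f_{z^+}$ and $\sup|f_z-f_{z^\pm}|$ is bounded below.

All these graphs pass through $p$. Hence a vertical graph that is very close to $\ell(z)$, $z\in Z'$, and disjoint from it, crosses $\ell(z^+)$ or $\ell(z^-)$. We will find such a graph inside a translate of some $\ell(z_1)$, contradicting \eqref{eq:NC}.

Let $E$ be the set of pairs $(z,z')\in Z'\times Z'$ with $x'\in\ell(z)$, where $z'=(\omega',x')$. Two points of $Z'$ with the same future have the same arc $\ell$, namely the stable arc through $p$. Choose $z,z'$ conditionally independent given a common future. Then $(z,z')\in E$ with positive probability, and $(z,x')$ has law $\mu\times\nu$ by Lemma~\ref{lem:types}(b). It follows that $(\mu\times\mu)(E)>0$.

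Approximate $1_E$ in $L^1(\mu\times\mu)$ by sums of products and apply the mean ergodic theorem. This shows that the average over $n_1,n_2\in[n,2n]$ of
\[
\iint1_E(z_2,F^{n_1}z_1)\,1_E(z_1,F^{n_2}z_2)\,d\mu(z_1)\,d\mu(z_2)
\]
tends to $(\mu\times\mu)(E)^2$. Fix a large $n$, and $n_i,z_i$ for which the integrand is $1$. Let $g_i$ be the fiber map of $F^{n_i}$ at $z_i$, and let $y_i\in\Ss$ be the second coordinate of $F^{n_i}z_i$. Then $y_1\in\ell(z_2)$ and $y_2\in\ell(z_1)$.

Start with $\ell(z_1)$ and pull it back alternately by $g_2$ and $g_1$, using (Z3). Continue as long as the graph to be pulled back by $g_i$ passes within $d=e^{-\kappa n/2}$ of $y_i$. This cannot go on forever: since $g_2g_1$ has finite order, we would obtain a vertical graph properly contained in $\ell(z_1)$.

So we reach a graph whose distance to the relevant $y_i$ lies between $d$ and $de^{\kappa n/50}$. By (Z2) it is disjoint from $g_i\ell(z_i)$. Pulling it back once more, we get a vertical graph that is disjoint from $\ell(z_i)$ and $de^{\kappa n/25}$-close to it, as required.
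\end{proof}

\subsection{Stretching across the stable arcs}

Our next goal is to construct conformal structures in which the stable arcs are short, while the generators keep bounded dilatation.

\begin{proposition}\label{pro:stretch}
There are $K\geq1$ and homeomorphisms $\varphi_W\colon\Ss\to\hat\C$, for $W\ge1$, such that $\varphi_Ws\varphi_W^{-1}$ is $K$-quasiconformal for every $s\in S$, with the following properties. Write $E_W(u)$ for the Dirichlet integral of $u\circ\varphi_W^{-1}$. Let $u_W$ be uniformly bounded continuous functions on $\Ss$, defined along a sequence $W\to\infty$.
\begin{enumerate}[(a)]
\item If $E_W(u_W)=o(W)$, then $\int(u_W\circ g-u_W)\,d\nu\to0$ for every $g\in G$.
\item If $E_W(u_W)=O(1/W)$ and $u_W\circ g-u_W\to0$ uniformly for every $g\in G$, then a subsequence of $u_W$ converges to a constant in $L^1(\nu)$.
\end{enumerate}
\end{proposition}

On $B$ we define
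\[
\theta(X,Y)=\mu_Z\{z:f_z(Y)<X\}.
\]
By \eqref{eq:NC} and Lemma~\ref{lem:atoms}, $\theta$ is continuous and is constant on each $\ell(z)$. Its value on $\ell(z)$ is uniformly distributed in $[0,1]$ under $\mu_Z$.

Let $b\colon\Ss\to[0,1]$ be smooth, supported in the interior of $B$, and equal to $1$ near $B_0=[-1,1]^2$. For a small $a>0$, put
\[
D(p,q)=d(p,q)+\sum_{g\in G}a^{|g|}\,\big|(b\theta)(gp)-(b\theta)(gq)\big|.
\]
This distance induces the usual topology, and $G$ acts by $D$-bi-Lipschitz maps.

\begin{lemma}\label{lem:lip}
If $a$ is small, $(\Ss,D)$ is locally bi-Lipschitz equivalent to open subsets of $\R^2$.
\end{lemma}

\begin{proof}
We work in a convex smooth chart. The function $H_{g,z}=(X-f_z(Y))\circ g$ is defined on $g^{-1}B$ and vanishes exactly on $g^{-1}\ell(z)$. Let
\[
\mathbf n_{g,z}=(b\circ g)\,\frac{\nabla H_{g,z}}{|\nabla H_{g,z}|},\qquad
V=\sum_{g\in G}a^{|g|}\int1_{\{H_{g,z}>0\}}\,\mathbf n_{g,z}\,d\mu_Z(z),
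\]
where the integrands are extended by zero. Put $R_g=C^{|g|+1}$, with $C$ large. Then $R_g$ bounds the derivatives of $b\circ g$, of $\mathbf n_{g,z}$ and of $\nabla H_{g,z}/|\nabla H_{g,z}|$. Moreover, $H_{g,z}$ is defined on the $1/R_g$-neighborhood of the support of $b\circ g$. Choose $a$ so that $\sum a^{|g|}R_g^3<\infty$.

Fix $p,q$, put $r=|p-q|$, and call $g$ \emph{near} if $r\le R_g^{-3}$. By Lemma~\ref{lem:atoms} we may ignore the arcs that pass through $p$ or $q$. Put
\[
\mathbf e_{g,z}=\big(1_{\{H_{g,z}(p)>0\}}-1_{\{H_{g,z}(q)>0\}}\big)\mathbf n_{g,z}(p),\qquad
\mathbf N=\sum_{g\text{ near}}a^{|g|}\int\mathbf e_{g,z}\,d\mu_Z.
\]
The elements that are not near contribute $O(r)$ to each of our sums, so
\[
V(p)-V(q)=\mathbf N+O(r).
\]
Since the $f_z$ are totally ordered, for near $g$ we have $\int|\mathbf e_{g,z}|\,d\mu_Z=b(gp)|\theta(gp)-\theta(gq)|$. Hence
\[
D(p,q)\asymp r+\sum_{g\text{ near}}a^{|g|}\int|\mathbf e_{g,z}|\,d\mu_Z.
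\]

We claim that the nonzero vectors $\mathbf e_{g,z}$, with $g$ near, all point in almost the same direction. Take two of them, and let $R$ be the larger of their constants $R_g$. In the ball of radius $R^{-2}$ about $p$, the corresponding arcs are almost straight, and both separate $p$ from $q$. By \eqref{eq:NC} they are almost parallel and one lies weakly on one side of the other. So $p$ is on the same side of both. Each vector is almost normal to its arc and points to the side of $p$, which proves the claim. It follows that $D(p,q)\asymp r+|\mathbf N|$.

By the mean value theorem, $\langle\mathbf e_{g,z},p-q\rangle\ge-R_gr^2$ for near $g$. Thus, for a small constant $c_0>0$, the map $\Phi=id+c_0V$ satisfies $\langle\Phi(p)-\Phi(q),p-q\rangle\ge r^2/2$. Consequently,
\[
|\Phi(p)-\Phi(q)|\asymp r+|\mathbf N|\asymp D(p,q).
\]
The map $\Phi$ is open by invariance of domain.
\end{proof}

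\begin{proof}[Proof of Proposition~\ref{pro:stretch}]
Derivatives and null sets will refer to the Lipschitz atlas of Lemma~\ref{lem:lip}. Consider the measurable $1$-forms $\vartheta_g=g^*(b\,d\theta)$.

These forms are pairwise proportional almost everywhere. Indeed, suppose that $\vartheta_{id}$ and $\vartheta_g$ are independent at a point $p$ of differentiability. Then $\theta$ is not locally constant at $p$ or at $gp$, so $p\in\ell(z)$ and $gp\in\ell(z')$ for some $z,z'\in Z$. The arc $\ell(z)$ separates $\{\theta<\theta(p)\}$ from $\{\theta>\theta(p)\}$, so it approaches $p$ along both half-lines of $\ker d\theta$. Therefore $\theta\circ g-\theta(gp)$ changes sign along it. This means that $g\,\ell(z)$ crosses $\ell(z')$, contradicting \eqref{eq:NC}.

It follows that $\mathbf q=(\sum_ga^{|g|}|\vartheta_g|)^2$ is a quadratic form of rank at most one. Let $\mathbf m_0$ be the round metric, which in our atlas is a semidefinite form, and put
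\[
\mathbf m_W=\mathbf m_0+W^2\mathbf q.
\]
The map $p\mapsto(p,(a^{|g|}(b\theta)(gp))_g)$ is a bi-Lipschitz embedding of $(\Ss,D)$ in $\R^3\times\ell^1(G)$, and Lipschitz maps into this space are differentiable almost everywhere. So each $\mathbf m_W$, $W\ge1$, is uniformly comparable to the Euclidean metric in charts. The measurable Riemann mapping theorem and uniformization give a homeomorphism $\varphi_W\colon\Ss\to\hat\C$ that is quasiconformal in charts and conformal for $\mathbf m_W$.

Each generator distorts $\mathbf m_0$ and $\mathbf q$ by bounded factors. This gives $K$ independent of $W$.

Since $\mathbf q$ has rank at most one, the area of $\mathbf m_W$ is $O(W)$. On $B_0$ we have $|d\theta|_{\mathbf m_W}\le1/W$ and $|dY|_{\mathbf m_W}=O(1)$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:CS}
\int_{B_0}|du\wedge d\theta|\le C\sqrt{E_W(u)/W},\qquad
\int_{B_0}|du\wedge dY|\le C\sqrt{WE_W(u)}.
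\end{equation}
By the area formula, these integrals bound the mean variation of $u$ along the arcs $\ell_0(z)=\ell(z)\cap B_0$ and along the horizontal segments of $B_0$, respectively. This holds for Lipschitz $u$, and by approximation for continuous $u$ of finite energy. Hence, if $E_W(u_W)=o(W)$, then for every $h\in G$,
\begin{equation}\label{eq:osc}
\int\osc_{\ell_0(z)}(u_W\circ h)\,d\mu_Z(z)\to0.
\end{equation}

To prove (a), take $z,z'$ conditionally independent given $\xi$. Almost surely there is $n$ such that $F^nz\in Z$ and both $g^nx$ and $g^nx'$ lie on $\ell_0(F^nz)$. There are only countably many possibilities for $n$ and $g^n$. So \eqref{eq:osc} shows that $u_W(gx)-u_W(gx')\to0$ in probability, for every $g\in G$. Therefore every weak limit of $u_W$ in $L^2(\nu)$ satisfies the hypothesis of Lemma~\ref{lem:LY}(b), and (a) follows.

To prove (b), use \eqref{eq:CS} to choose horizontal segments on which the $u_W$ have uniformly bounded variation. The arcs $\ell_0(z)$ meet each segment in the order given by $\theta$. By Helly's selection theorem and \eqref{eq:osc}, a subsequence of $u_W(x)$ converges in $L^1(\mu_Z)$. Hence it converges in measure on a set of positive $\nu$-measure. Every weak limit in $L^2(\nu)$ is $G$-invariant, so the limit is a constant. By asymptotic invariance, the convergence holds on all translates of that set, and by ergodicity these cover almost all of $\Ss$.
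\end{proof}

\subsection{End of the proof of Theorem~\ref{thm:cross}}

Write $g_W=\varphi_Wg\varphi_W^{-1}$ and $\nu_W=(\varphi_W)_*\nu$. We let $W\to\infty$ and pass to subsequences freely. We may compose $\varphi_W$ with any M\"obius map, since this does not change $E_W$.

In any such normalization, if $\nu_W\to\bar\nu$, then $(g_W)_*\nu_W\to\bar\nu$ for every $g\in G$, by Proposition~\ref{pro:stretch}(a). We shall repeatedly use the following observation:
\begin{itemize}
\item[$(\dagger)$] If the $g_W$ converge to homeomorphisms for all $g$ in a subgroup of finite index, then $\bar\nu$ is supported on at most two points.
\end{itemize}
Indeed, the limit action is quasiconformal, preserves $\bar\nu$, and is faithful by Newman's theorem. As $G$ is infinite, $(\dagger)$ follows from Proposition~\ref{pro:measure}.

\subsubsection*{Step 1: the measure splits in two halves}
Since $\nu_W$ is non-atomic, we can normalize so that its center of mass in $\R^3$ is the origin. If some $g_W$ degenerates at $p$, then $\bar\nu(p)\ge1-\bar\nu(p)$. If none degenerates, $(\dagger)$ applies. In both cases $\bar\nu$ consists of two antipodal atoms of mass $\frac12$, which we place at $0$ and $\infty$.

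If $g_W$ converges, its limit fixes or exchanges $0$ and $\infty$. If it degenerates, say at $0$, then it sends the half of the mass near $\infty$ close to $0$. It must then send the other half close to $\infty$. So, up to sets of mass $o(1)$, every $g$ preserves or exchanges the two halves.

The elements that preserve them form a subgroup $G_0$ of index at most two. For $g\in G_0$, the maps $g_W$ converge to a homeomorphism fixing $0$ and $\infty$.

\subsubsection*{Step 2: a long annulus}
Among the closed Euclidean discs of $\nu_W$-mass at least $\frac14$ centered in the closed unit disc, take one of minimal radius $r_1$. Its radius and center tend to $0$, and after a translation we may assume that its center is $0$. By \emph{scale $r$} we mean the normalization $\varphi_W/r$.

Fix finitely many generators of $G_0$, and let $K'$ bound the dilatations of their conjugates. Let $\mc K$ be the set of $K'$-quasiconformal maps that fix $\infty$ and a point $p$ with $|p|\le1$, and under which the unit circle about $p$ meets its image. It is compact. Let $\mc K'$ be a compact neighborhood of $\mc K$ in the space of $K'$-quasiconformal homeomorphisms.

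Consider a sequence of scales $r\in[r_1,1]$ at which all the generators lie in $\mc K'$. By $(\dagger)$, any limit measure is supported on $\infty$ and a point $p$ with $|p|\le1$. The limit maps cannot exchange these points, by the definition of $G_0$. Being periodic, they belong to $\mc K$.

At scale $1$ the generators converge to elements of $\mc K$, and they vary continuously with $r$. By the previous paragraph, for large $W$ they cannot reach the boundary of $\mc K'$. So they lie in $\mc K'$ at \emph{every} scale $r\in[r_1,1]$.

At scale $r_1$, the atom at $p$ has mass exactly $\frac14$, by minimality. At scales with $r/r_1\to\infty$ we have $p=0$, so annuli $\{r/C\le|z|\le Cr\}$ have mass $o(1)$. Hence there are radii $r_2<r_3$ such that
\[
\nu_W\{|z|\le r_2\}\to\tfrac13,\qquad\nu_W\{|z|\le r_3\}\to\tfrac25,
\]
and they satisfy $r_2/r_1\to\infty$, $r_3\to0$ and $L:=\log(r_3/r_2)\to\infty$. Put $A=\{r_2\le|z|\le r_3\}$.

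At the scales in $[r_2,r_3]$, the conjugates of each $g\in G_0$ form a relatively compact family whose limits fix $0$ and $\infty$. In particular, $g_W$ changes $\log|z|$ by a bounded amount on $A$, and on any enlargement of $A$ by a fixed factor.

\subsubsection*{Step 3: $L=o(W)$}
Let $u_W$ be $0$ on $\{|z|\le r_2\}$, $1$ on $\{|z|\ge r_3\}$, and affine in $\log|z|$ in between. We view it as a function on $\Ss$. Its energy is $2\pi/L$, and $u_W\circ g-u_W\to0$ uniformly for $g\in G_0$.

Write $G=G_0\cup g_0G_0$ and put $u'_W=\min(u_W,u_W\circ g_0)$. These functions are asymptotically invariant under all of $G$, and have energy $O(1/L)$. They vanish on sets of mass at least $\frac13-o(1)$. By Proposition~\ref{pro:stretch}(a), $\int(1-u'_W)\,d\nu\le\frac45+o(1)$. So no subsequence converges to a constant, and Proposition~\ref{pro:stretch}(b) gives $L=o(W)$.

\subsubsection*{Step 4: rotation numbers}
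Let $g\in G_0$ have order $k$. On enlargements of $A$, choose a continuous branch $\Delta_g$ of $\frac1{2\pi}\arg(g_W(z)/z)$. The function
\[
\tau(g)=\frac1k\sum_{j=0}^{k-1}\Delta_g\circ g_W^j
\]
is a constant in $\frac1k\Z$. We choose the branch so that $\tau(g)\in[0,1)$, and we may assume that $\tau(g)$ does not depend on $W$. It is the rotation number of any limit of $g_W$ at a scale in $[r_2,r_3]$. By \S\ref{sec:qc}, $\tau(g)=0$ only if $g=id$.

By Step 2, $\Delta_g$ has bounded oscillation on round subannuli of bounded modulus. Comparing with $\tau(g)$, we see that it is uniformly bounded. By quasiconformality, its energy on each such subannulus is bounded too.

Let $\phi$ be equal to $1$ on $A$ and decrease to $0$, affinely in $\log|z|$, over one unit on each side. Then $\phi\Delta_g$ has energy $O(L)=o(W)$. For $h\in G_0$, the function $\phi\circ h_W-\phi$ is supported on a set of mass $o(1)$. So Proposition~\ref{pro:stretch}(a) gives
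\[
\int\phi\cdot(\Delta_g\circ h_W-\Delta_g)\,d\nu_W\to0,\qquad g,h\in G_0,
\]
while $\int\phi\,d\nu_W\to\frac1{15}$. Taking for $h$ the powers of $g$, we see that the mean of $\Delta_g$ with respect to $\phi\,d\nu_W$ tends to $\tau(g)$.

The function $\Delta_{gh}-\Delta_g\circ h_W-\Delta_h$ is an integer constant. Taking means, we conclude that $\tau\colon G_0\to\R/\Z$ is an injective homomorphism. Thus $G_0$ is a finitely generated periodic abelian group, and so $G$ is finite.

This contradiction shows that \eqref{eq:NC} is false, and completes the proofs of Theorem~\ref{thm:cross} and of Theorems A and B.\qed

\section{Some questions}

Smoothness enters our argument through Pesin theory and through Step 2 in the proof of Proposition~\ref{pro:prop}. The number of derivatives needed in that step depends on the action.

\begin{question}
Does Theorem A hold for $C^2$ diffeomorphisms? Does it hold for homeomorphisms?
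\end{question}

Periodic groups contain no free subgroups, so Theorem B is a special case of a possible analogue of Margulis' alternative for the circle.

\begin{question}
Does every subgroup of $\Diff^\infty(\Ss)$ either preserve a probability measure or contain a non-abelian free group?
\end{question}

\end{document}
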